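\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\title{The entropy of the determinant of a random integer matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an $n\times n$ matrix whose entries are i.i.d., with a fixed finitely supported law on $\Z$ that charges two consecutive integers. We show that the entropy of $\det A$ equals the expected logarithm of its size, up to a power of $\log n$. It follows that $\pm1$ matrices have $n^{n/2}e^{O(n)}$ distinct determinants, which proves Vu's conjecture that this number is superexponential. It also follows that $\det A$ is squarefree with limiting probability $\prod_{i\ge2}\zeta(i)^{-1}$. The proof swaps a column for a uniform element of the cokernel, and measures the cost in relative entropy.
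\end{abstract}

\tableofcontents

\section{Overview}

The determinant of a discrete random matrix is well understood in two respects. We know its size, which is $n^{n/2}e^{O(n)}$, and we know its reduction modulo a fixed integer. Much less is known about the integer itself.

The usual arguments fix all columns but one and use the randomness of the last. A single column takes only $e^{O(n)}$ values, so these arguments cannot see events of probability below $e^{-O(n)}$.

The purpose of this paper is to pass that barrier. We show that the determinant is spread over the integers of its size almost as evenly as possible. Our starting point is Lvov's column-swapping estimate for matrices over finite local rings \cite{Lvov}.

\subsection{Introduction}

Let $\xi$ be an integer-valued random variable with finite support. We assume that for some $w\in\Z$,
\[
\alpha:=\min\big(\Prob(\xi=w),\Prob(\xi=w+1)\big)>0 .
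\]
Let $A_n$ be the top left $n\times n$ corner of an infinite array of independent copies of $\xi$. Let $S_n$ be a uniformly random $n\times n$ matrix with entries $\pm1$. Constants may depend on $\xi$. We write $H$ for Shannon entropy and $I$ for mutual information.

\paragraph{What is known about the determinant.}
\begin{enumerate}
\item[] \textit{Its size.} Nguyen and Vu \cite{NV14} proved that $\log|\det S_n|-\frac12\log (n-1)!$, divided by $(\frac12\log n)^{1/2}$, converges to a standard Gaussian. In particular,
\begin{equation}\label{eq:size}
\Prob\big(|\det S_n|\ge \sqrt{n!}/n\big)\to1 .
\end{equation}
\item[] \textit{Finitely many primes.} Wood \cite{Wood} proved that for a finite set of primes $P$ and finite abelian $p$-groups $G_p$,
\begin{equation}\label{eq:wood}
\Prob\big(\mathrm{coker}(A_n)\otimes\Z_p\cong G_p\ \text{ for all }p\in P\big)\to\prod_{p\in P}\frac{\prod_{i\ge1}(1-p^{-i})}{|\Aut G_p|}.
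\end{equation}
\item[] \textit{All primes at once.} Nguyen and Wood \cite{NW} found the limiting probability that the cokernel is cyclic. This concerns ranks modulo $p$, and does not separate $\Z/p$ from $\Z/p^2$ for large $p$.
\end{enumerate}

\paragraph{Two problems.} Vu conjectured that $\Prob(\det S_n=x)\le n^{-(1/2+o(1))n}$ for every $x\ne0$. He also singled out the weaker conjecture that $\det S_n$ takes superexponentially many values \cite{Vu14,Vu21}. The earlier bounds that we know of are exponential; see \cite{KKS,Tik} for probabilities and \cite{Shah} for the number of values.

The second problem is to find the probability that $\det A_n$ is squarefree. Formula (\ref{eq:wood}) predicts the answer, but one must exclude square factors $p^2$ with $p$ as large as $n^{n/4}$. To our knowledge this has not been done.

\subsubsection{The main results of this paper}

Put $D_n=\max(1,|\det A_n|)$ and $\ell_n=\E\log D_n$.

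\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following hold for all large $n$.
\begin{itemize}
\item[(A)] $|H(D_n)-\ell_n|\le(\log n)^C$.
\item[(B)] Let $p_n(x)=\Prob(D_n=x)$. With probability at least $1-1/\log n$,
\[
p_n(D_n)\le \exp\big((\log n)^C\big)\big/D_n .
\]
Hence every set $E$ of positive integers satisfies
\begin{equation}\label{eq:sets}
\Prob(D_n\in E)\le\frac1{\log n}+\exp\big((\log n)^C\big)\sum_{x\in E}\frac1x .
\end{equation}
\end{itemize}
\end{theorem}

For sign matrices this has the following consequence.

\begin{theorem}\label{thm:sign}
There is a constant $C$ such that the following hold for all large $n$.
\begin{itemize}
\item[(A)] The number of values of $\det S_n$ lies between
\[
2^{-n}\sqrt{n!}\,\exp\big(-(\log n)^C\big)\qquad\text{and}\qquad 2^{2-n}n^{n/2}+1 .
\]
\item[(B)] There is a set $E_n\subset\Z$ with $\Prob(\det S_n\in E_n)\to1$ such that
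\[
\Prob(\det S_n=x)\le 2^n\exp\big((\log n)^C\big)\big/\sqrt{n!}\qquad\text{for all }x\in E_n .
\]
\end{itemize}
\end{theorem}

Statement (A) proves the weaker conjecture with the optimal exponent. Statement (B) gives the bound of the stronger conjecture for all $x$ outside a set of total probability $o(1)$. We do not prove that bound for every $x\neq0$.

The second problem is settled in full.

\begin{theorem}\label{thm:squarefree}
We have
\[
\lim_{n\to\infty}\Prob(\det A_n\text{ is squarefree})=\prod_{i\ge2}\zeta(i)^{-1}=0.4357\ldots
\]
\end{theorem}

\subsubsection{Method of proof}

The idea of \cite{Lvov} is that an i.i.d.\ column is nearly uniform in the quotient by the other columns. It can then be exchanged for a uniform column without much affecting the determinant.

Over $\Z$ this is false as it stands. The quotient $\Z^n/A_n\Z^n$ has $n^{n/2}e^{O(n)}$ elements, and a column can reach only $e^{O(n)}$ of them. We therefore do not condition on the matrix. We condition only on how a few auxiliary rows and columns sit in the quotient and its dual. Given this information, a new column is close to uniform in relative entropy (Theorem \ref{thm:swap}).

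The proof compares a random column with a standard basis vector. We show that the random column is closer to uniform by a definite factor. On the other hand, a basis vector for $A_n$ carries about the same information as a random column for $A_{n-1}$. Together these facts give a contracting recursion in $n$.

\subsubsection{Related work}

A replacement method close to that of \cite{Lvov} was found independently by Shen \cite{Shen}. Exponentially accurate estimates modulo large primes are due to Maples \cite{Maples}, Nguyen and Wood \cite{NW}, and Eberhard \cite{Eberhard}.

Several of our tools are borrowed. Conditioning on extra samples to create approximate independence is the pinning method of Montanari \cite{Montanari}, which was applied to random matrices in \cite{ACGM}. Comparing sizes $n$ and $n-1$ is in the spirit of the cavity method \cite{ASS}. In \S\ref{sec:entropy} we use entropic sumset inequalities \cite{Tao}, and the binary expansion argument for sums of dilates \cite{Bukh,GGMT}. Lemma \ref{lem:good} follows the primes that divide a minor, as in \cite{NW}. In \S\ref{sec:medium} we use the level set argument of Hal\'asz, in the form of \cite{NV11}.

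\subsubsection{Outline of the paper}

In \S\ref{sec:swap} we state the column-swapping estimate and deduce the three theorems from it. We then reduce the estimate to inequalities that are proved in \S\ref{sec:entropy} and \S\ref{sec:group}. The last section treats primes of intermediate size. It is needed only for Theorem \ref{thm:squarefree}, and can be read on its own.

\section{The column-swapping estimate and its consequences}\label{sec:swap}

\subsection{Preliminary definitions}

Fix a large integer $N$ and put $L=\log N$. In \S\S\ref{sec:swap}--\ref{sec:group}, $n$ lies between $N/3$ and $N$ unless we say otherwise. We write
\[
X\lesssim Y\qquad\text{to mean}\qquad X\le Y+L^{C},
\]
where $C$ depends only on $\xi$. Note that the error is additive.

An event is \emph{negligible} if its probability is $O(N^{-4})$. The random variables whose entropies we take are functions of $O(N^2)$ copies of $\xi$, so they have $\exp(O(N^2))$ possible values. Changing them on a negligible event therefore changes each entropy, or conditional entropy, by $O(1)$. We use this without further comment.

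When $A_n$ is nonsingular, let $\Lambda_n=\Z^n/A_n\Z^n$, and let $\Lambda_n^*$ be the quotient of the integer row vectors by the rows of $A_n$. Both have order $D_n$. They are dual under the pairing $(u,v)\mapsto uA_n^{-1}v\in\Q/\Z$.

Let $V$ be an $n\times k$ matrix and $U$ an $l\times n$ matrix. Their entries are copies of $\xi$, independent of each other and of $A_n$.

\begin{lemma}\label{lem:good}
There are integers $r=O(L)$ and $k_0=O(L)$ such that, for $k,l\ge k_0$, the following hold with probability $1-O(N^{-10})$.
\begin{enumerate}
\item $A_n$ is nonsingular and $\|A_n^{-1}\|\le N^{11}$.
\item $\Lambda_n$ is generated by $r$ elements.
\item The columns of $V$ generate $\Lambda_n$, and the rows of $U$ generate $\Lambda_n^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{LTV}, the smallest singular value of $A_n$ is at most $s/\sqrt n$ with probability at most $Cs+2e^{-cn}$, for every $s\ge0$. This gives 1.

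A vector with independent entries distributed as $\xi$ lies in a given subspace of $\mathbb F_p^m$ of codimension $j$ with probability at most $(1-\alpha)^j$. This is because, in a suitable order, $j$ of its coordinates are determined by the others.

Let $R_m$ be the largest corank of $A_m$ modulo a prime. Passing to $A_{m+1}$ raises each corank by at most one. It lowers the corank if the new column is outside the old column space and the new row is outside the old row space. A nonzero $\det A_m$ has at most $N^2$ prime factors. Hence
\[
R_{m+1}\le\max(R_m-1,r)
\]
except with probability $2N^2(1-\alpha)^r+O(e^{-cm})$. Starting from $m=\lfloor n/3\rfloor$, where $R_m\le n/3$, we obtain 2 if $r$ is a large multiple of $L$.

Finally, fix a prime $p\mid D_n$. Until the columns of $V$ span $\Lambda_n/p\Lambda_n$, each one enlarges the span with probability at least $\alpha$. At most $r$ enlargements are needed. If $k_0$ is a large multiple of $L$, the probability of failure is at most $N^{-12}$. Summing over $p$, and treating $U$ in the same way, gives 3.
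\end{proof}

We call the event in Lemma \ref{lem:good} the \emph{good event}. From now on $k_0\le k,l\le 2L^6$.

\begin{definition}
Let $T=T_n(k,l)$ be the matrix $UA_n^{-1}V$ reduced modulo $\Z$. For a column $z\in\Z^n$ and a row $z'$, put
\[
[z]=UA_n^{-1}z\in(\Q/\Z)^l,\qquad [z']=z'A_n^{-1}V\in(\Q/\Z)^k .
\]
Let $\Gamma$ be the group of all $[z]$, and $\Gamma^*$ the group of all $[z']$. If $A_n$ is singular, all of these are set to zero.
\end{definition}

On the good event, these maps identify $\Lambda_n$ with $\Gamma$ and $\Lambda_n^*$ with $\Gamma^*$. Moreover $\Gamma$ is spanned by the columns of $T$, and $\Gamma^*$ by its rows. The pairing is also determined by $T$: if $[z]=Tj$ with $j\in\Z^k$, then $z'A_n^{-1}z\equiv[z']j$ modulo $\Z$.

\begin{definition}
Let $v$ be a further independent column with entries distributed as $\xi$, and let $e$ be the last standard basis vector. Define
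\begin{align*}
\beta_n(k,l)&=\ell_n-H([v]\mid T),\\
\eps_n(k,l)&=\ell_n-H([e]\mid T),\\
\Phi_n(k,l)&=(k+l)\ell_n-H(T).
\end{align*}
\end{definition}

Up to $O(1)$, the number $\beta_n$ is the average relative entropy of the law of $[v]$, given $T$, with respect to the uniform law on $\Gamma$. The same is true of $\eps_n$ and $[e]$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $\Phi_n(k,l)=\Phi_n(l,k)$, and $\Phi_n(k+1,l)-\Phi_n(k,l)=\beta_n(k,l)$.
\item $\beta_n$ and $\eps_n$ are nondecreasing in $k$, and lie between $-O(1)$ and $N^2$.
\item $0\lesssim\Phi_n(k,l)\le N^2$.
\item $|\ell_n-\ell_{n-1}|=O(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Transposition gives the symmetry in 1, and the chain rule gives the difference. Statement 2 holds because conditioning reduces entropy, because $|\Gamma|=D_n$ on the good event, and because $\ell_n=O(NL)$. The last fact also gives the upper bound in 3.

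On the good event, $T$ is determined by its kernel in $\Z^k$, which has index $D_n$, together with $l$ characters of the quotient. By Hermite normal form, there are at most $X^k(1+\log X)^k$ sublattices of index at most $X$. So, given $j=\lceil\log D_n\rceil$, the matrix $T$ has at most $e^{j(k+l)}(1+j)^k$ possible values. As $j$ has $O(NL)$ values, 3 follows.

The ratio $\det A_{n-1}/\det A_n$ is an entry of $A_n^{-1}$. Its reciprocal is the Schur complement of $A_{n-1}$ in $A_n$. Both are at most $N^{O(1)}$ in absolute value outside a negligible event, which gives 4.
\end{proof}

Since $\beta_n\ge-O(1)$, we may enlarge the coefficient of $\beta_n$ on the right of $\lesssim$ to any power of $L$.

\subsection{Formulation of the column-swapping estimate}

\begin{theorem}[Column-swapping estimate]\label{thm:swap}
There is a constant $C$ such that
\[
\beta_n(k,l)\le L^C\qquad\text{for } 3N/4\le n\le N\text{ and }k_0\le k,l\le2k_0 .
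\]
\end{theorem}

Given $A_n$, the entropy of $[v]$ is $O(n)$. The theorem says that, given only $T$, it is $\ell_n$ up to a power of $\log n$.

\subsubsection{Corollaries of Theorem \ref{thm:swap}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $N=n$ and $k=l=k_0$. Theorem \ref{thm:swap} and Proposition \ref{prop:group}(A) show that $\ell_n-H(D_n)\le K$, where $K$ is a power of $\log n$. We may assume $K\ge(\log n)^2$.

Let $Z=\log(D_np_n(D_n))$, so that $\E Z=\ell_n-H(D_n)$. By Hadamard's inequality $\log D_n=O(n\log n)$, and therefore
\[
\E e^{-Z}=\sum_{x:\,p_n(x)>0}\frac1x=O(n\log n).
\]
By Jensen's inequality, the negative part of $Z$ has expectation $O(\log n)$. This proves (A). It also shows that the positive part of $Z$ has expectation at most $2K$. Markov's inequality now gives (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
Let $\xi$ be uniform on $\{0,1\}$. Normalize the first row and column of $S_n$ by changes of sign, and subtract the first row from the others. This shows that $|\det S_n|$ has the law of $2^{n-1}|\det A_{n-1}|$. The upper bound in (A) then follows from Hadamard's inequality.

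Consider the integers $x\ge2^{1-n}\sqrt{n!}/n$ with $p_{n-1}(x)\le\exp((\log n)^C)/x$. By (\ref{eq:size}) and Theorem \ref{thm:main}(B), they carry probability $1-o(1)$. Let $E_n$ consist of the numbers $\pm2^{n-1}x$. After increasing $C$, this gives (B). The lower bound in (A) follows from (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:squarefree}]
Let $C$ be as in (\ref{eq:sets}), and put $Y=\exp((\log n)^{C+1})$. Let $E$ be the set of integers up to the Hadamard bound that are divisible by $p^2$ for some $p>Y$. Then $\sum_{x\in E}1/x=O(n\log n)/Y$. So $\Prob(D_n\in E)\to0$ by (\ref{eq:sets}). The matrix is singular with probability $o(1)$.

By Proposition \ref{prop:medium}, for fixed $P$,
\[
\sum_{P<p\le Y}\Prob(p^2\mid\det A_n)\le 8/P+o(1).
\]
Finally, $p^2\nmid\det A_n$ exactly when the $p$-part of the cokernel is $0$ or $\Z/p$. By (\ref{eq:wood}), the probability that this holds for every $p\le P$ tends to
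\[
\prod_{p\le P}\Big(1+\frac1{p-1}\Big)\prod_{i\ge1}(1-p^{-i})=\prod_{p\le P}\ \prod_{i\ge2}(1-p^{-i}).
\]
Let $P\to\infty$.
\end{proof}

\subsection{Proof of the column-swapping estimate, using the results of \S\ref{sec:entropy} and \S\ref{sec:group}}

We need three inequalities. They hold for $2N/5\le n\le N$ and $k_0\le k,l\le L^6$. Write
\[
\beta_n^+(k,l)=\beta_n(k,l)+\beta_n(l,k+1)=\Phi_n(k+1,l+1)-\Phi_n(k,l).
\]

\begin{itemize}
\item By Proposition \ref{prop:compare}, there are an integer $t$ with $L\le t=O(L^2)$ and a constant $C_0\ge1$ such that
\begin{equation}\label{eq:I}
\beta_n\lesssim3t(\eps_n-\beta_n)+C_0t\,\eta_n .
\end{equation}
Here all terms are evaluated at $(k,l)$, and
\begin{equation}\label{eq:eta}
\eta_n(k,l)=(\beta_n+\eps_n)(k+t,l)-(\beta_n+\eps_n)(k,l)\ge0 .
\end{equation}
\item By Proposition \ref{prop:delete},
\begin{equation}\label{eq:II}
\eps_n(k,l)+\eps_n(l,k)\lesssim\Phi_{n-1}(k,l)+\beta^+_{n-1}(k,l)-\Phi_n(k,l).
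\end{equation}
\item By Proposition \ref{prop:group}(B),
\begin{equation}\label{eq:III}
\Phi_n(k,l)\lesssim k\beta_n(k,l)+l\beta_n(l,k)+CL^2\sum_{s=1}^{r+1}\beta^+_{n-s}(k,l).
\end{equation}
\end{itemize}

\paragraph{Averaging over $k$ and $l$.}
To dispose of $\eta_n$, we choose $k$ and $l$ at random. Put $W=8C_0t^2$. Let $k$ and $l$ be independent, each taking the integer value $j\in[k_0,k_0+20WL]$ with probability proportional to $(1-1/W)^j$. Note that $WL=O(L^5)$. A bar denotes the average over $k$ and $l$.

Suppose that $-O(1)\le f\le 2N^2$ and $1\le j\le t$. Then
\begin{equation}\label{eq:shift}
\overline{f(k+j,l)}\lesssim(1+2j/W)\,\overline{f(k,l)},
\end{equation}
and the same holds for a shift in $l$. Indeed, the shift multiplies each weight by $(1-1/W)^{-j}$, and the values pushed past the end of the range have total weight $O(N^{-19})$.

By (\ref{eq:shift}), $\bar\eta_n\lesssim(2t/W)(\bar\beta_n+\bar\eps_n)$. So (\ref{eq:I}) gives
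\[
\bar\beta_n\lesssim3t(\bar\eps_n-\bar\beta_n)+\tfrac14(\bar\beta_n+\bar\eps_n)=(3t+\tfrac14)(\bar\eps_n-\bar\beta_n)+\tfrac12\bar\beta_n .
\]
With $\gamma=1/(7t)$, we conclude that
\begin{equation}\label{eq:gain}
(1+\gamma)\bar\beta_n\lesssim\bar\eps_n .
\end{equation}

\paragraph{The recursion.}
Define
\[
\Psi_n=\bar\Phi_n+2(1+\gamma)\bar\beta_n .
\]
By (\ref{eq:shift}), and since $2/W\le\gamma$, we have $\overline{\beta^+_n}\lesssim(2+\gamma)\bar\beta_n$. Hence (\ref{eq:gain}) and the average of (\ref{eq:II}) give
\begin{equation}\label{eq:step}
\Psi_n\lesssim\bar\Phi_n+2\bar\eps_n\lesssim\bar\Phi_{n-1}+(2+\gamma)\bar\beta_{n-1}=\Psi_{n-1}-\gamma\bar\beta_{n-1}.
\end{equation}

Let $N/2\le n<N$, and put $G_n=\sum_{s=0}^{r+1}\bar\beta_{n-s}$. One application of (\ref{eq:step}), followed by the average of (\ref{eq:III}), gives
\[
\Psi_{n+1}\lesssim\Psi_n\lesssim L^7G_n .
\]
Applying (\ref{eq:step}) $r+2$ times gives
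\[
\Psi_{n+1}\lesssim\Psi_{n-r-1}-\gamma G_n .
\]
Multiply the first inequality by $\mu=\gamma L^{-7}$ and add the second. We obtain
\[
(1+\mu)\Psi_{n+1}\le\Psi_{n-r-1}+L^C .
\]

We always have $\Psi_n=O(N^2)$, and $\mu^{-1}=O(L^9)$. For $n\ge3N/4$, the last inequality can be iterated at least $N/(5(r+2))$ times. Therefore $\Psi_n\le1+L^C/\mu$.

Since $\bar\Phi_n\gtrsim0$, it follows that $\bar\beta_n\lesssim0$. Each pair $(k,l)\in[k_0,2k_0]^2$ has probability at least $1/(4W^2)$, and $\beta_n\ge-O(1)$ everywhere. This proves Theorem \ref{thm:swap}. \qed

\section{Two entropy inequalities}\label{sec:entropy}

\textit{Short Summary.} We show that a random column is closer to uniform than a basis vector. We then show that basis vectors for $A_n$ can be traded for random rows and columns for $A_{n-1}$. In this section and the next, $2N/5\le n\le N$ and $k_0\le k,l\le L^6$.

\subsection{A random column against a basis vector}

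Let $J=\lceil5\log_2N\rceil$. Let $m=O(L)$ be a positive integer with $NJ(1-2\alpha)^m\le N^{-10}$, and put $t=Jm$. Choose integers $c_1=1,c_2,\dots,c_t$ so that:
\begin{itemize}
\item each ratio $c_{j+1}/c_j$ is $-1$ or $-2$;
\item each of $1,2,\dots,2^{J-1}$ occurs exactly $m$ times among the $|c_j|$.
\end{itemize}

Let $v_1,\dots,v_t$ be new independent copies of $v$. Let $v_j^\circ$ be $v_j$ with its last coordinate replaced by $w$. Put
\[
a=[e],\qquad x_j=[v_j^\circ],\qquad S=\sum_{j=1}^tc_jx_j .
\]

\begin{lemma}\label{lem:wide}
$H(S\mid T)\ge\ell_n-O(1)$.
\end{lemma}

\begin{proof}
Sample each entry of each $v_j$ in two stages. With probability $2\alpha$ it is $w$ plus a fair bit, and otherwise it is drawn from the remaining part of the law of $\xi$. Outside a negligible event, for each coordinate $i<n$ and each $s<J$, some $j$ with $|c_j|=2^s$ has a fair bit in coordinate $i$. Select one such bit for each pair $(i,s)$. Condition on everything except the values of the selected bits.

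The vector $z=\sum_jc_jv_j^\circ$ is then uniform on the integer points of a box. The box has $2^J\ge N^5$ points in each of the first $n-1$ directions, and one point in the last.

Outside a negligible event, the last row of $A_n$ contains both $w$ and $w+1$. The difference of the two corresponding columns is a vector $g\in A_n\Z^n$ with bounded entries and last coordinate $1$. Let $i$ be uniform in $\{1,\dots,N^3\}$, independently of $z$. Then $z+ig$ has the same class in $\Lambda_n$ as $z$. It is uniform on $2^{J(n-1)}N^3$ distinct points. These lie in a box with $n-1$ sides of length $2^J+O(N^3)$ and one side of length $N^3$.

The lattice $A_n\Z^n$ has a fundamental domain of volume $D_n$ whose $\ell^\infty$ diameter is $O(N)$. By comparing volumes, a coset has at most $D_n^{-1}\prod_i(s_i+O(N))$ points in a box with sides $s_i$. So each class in $\Lambda_n$ has conditional probability at most
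\[
D_n^{-1}\big(1+O(N^{-2})\big)^n\le2/D_n .
\]
On the good event $S=[z]$ determines this class. The lemma follows, because conditioning does not increase entropy.
\end{proof}

\begin{prop}\label{prop:compare}
Inequality (\ref{eq:I}) holds.
\end{prop}

\begin{proof}
All entropies in this proof are conditional on $T$. Put
\[
h=H([v])=\ell_n-\beta_n,\qquad \delta=h-H(a)=\eps_n-\beta_n,\qquad\kappa=\eta_n+t .
\]

\emph{Step 1: the $x_j$ are nearly independent.}
The matrix $T$, together with $[v_1],\dots,[v_j]$, is a copy of $T_n(k+j,l)$. Therefore
\begin{align*}
H\big([v_t]\bigm|a,[v_1],\dots,[v_{t-1}]\big)
&=\ell_n-\beta_n(k+t-1,l)\\
&\qquad-\big(\eps_n(k+t,l)-\eps_n(k+t-1,l)\big).
\end{align*}
By monotonicity in $k$, this is at least $h-\eta_n$. The last coordinates of the $v_j$ have total entropy $O(t)$, and are independent of $(T,a,x_1,\dots,x_t)$. Conditioning on them, and using the symmetry of the $x_j$, we get
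\begin{equation}\label{eq:lower}
H\big(x_j\bigm|a,(x_i)_{i\ne j}\big)\ge h-O(\kappa).
\end{equation}

Next, let $h_i=H(x_1+(i-w)a)$. Each $h_i$ is at least $H(x_1\mid a)\ge h-O(\kappa)$. The average $\sum_i\Prob(\xi=i)h_i$ is the entropy of $[v_1]$ given the last coordinate of $v_1$, so it is at most $h$. The values $i=w$ and $i=w+1$ both have weight at least $\alpha$. Hence
\begin{equation}\label{eq:upper}
H(x_j)\le h+O(\kappa),\qquad H(x_j+a)\le h+O(\kappa).
\end{equation}

\emph{Step 2: short sums.}
We use submodularity in the following form. If each of $X$ and $Y$ determines $F$, and the pair $(X,Y)$ determines $G$, then
\begin{equation}\label{eq:submod}
H(F)\le H(X)+H(Y)-H(G).
\end{equation}
For random elements $X,Y,Z$ of an abelian group, apply this to the pairs $(X,Y+Z)$ and $(X+Y,Z)$. The result is
\begin{equation}\label{eq:three}
H(X+Y+Z)\le H(X+Y)+H(Y+Z)+H(X)-H(X,Y\mid Z).
\end{equation}
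No independence is assumed here.

Each of $(x_1,x_2)$ and $(x_1+a,x_2+a)$ determines $x_1-x_2$, and together they determine $(x_1,x_2,a)$. By (\ref{eq:lower}), (\ref{eq:upper}) and (\ref{eq:submod}),
\begin{equation}\label{eq:diff}
H(x_1-x_2)\le4h-\big(2h+H(a)\big)+O(\kappa)=h+\delta+O(\kappa).
\end{equation}
The left side is at least $h-O(\kappa)$, by (\ref{eq:lower}). Thus $\delta\ge-O(\kappa)$.

Taking $(X,Y,Z)=(-x_2,x_1,-x_3)$ in (\ref{eq:three}) gives
\[
H(x_1-x_2-x_3)\le h+2\delta+O(\kappa).
\]
Each of $(x_1,x_2)$ and $(x_1-x_2-x_3,\,x_2-x_3)$ determines $x_1-2x_2$, and together they determine $(x_1,x_2,x_3)$. So (\ref{eq:submod}) gives $H(x_1-2x_2)\le h+3\delta+O(\kappa)$. With (\ref{eq:diff}), we have
\begin{equation}\label{eq:dilate}
H(x_1+qx_2)\le h+3\delta+O(\kappa)\qquad\text{for }q\in\{-1,-2\}.
\end{equation}

\emph{Step 3: the long sum.}
Let $S^{(j)}=\sum_{i\ge j}(c_i/c_j)x_i$, so that $S^{(1)}=S$ and $S^{(t)}=x_t$. For $j<t$, put $q=c_{j+1}/c_j$. Apply (\ref{eq:three}) with
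\[
X=x_j,\qquad Y=qx_{j+1},\qquad Z=S^{(j)}-X-Y .
\]
Then $Y+Z=qS^{(j+1)}$, whose entropy is at most $H(S^{(j+1)})$. Multiplication by $q$ on $(\Q/\Z)^l$ has a kernel of size at most $2^l$. So (\ref{eq:lower}) gives $H(X,Y\mid Z)\ge2h-O(\kappa+l)$. Using (\ref{eq:dilate}), we obtain
\[
H(S^{(j)})\le H(S^{(j+1)})+3\delta+O(\kappa+l).
\]
Summing over $j$, and recalling that $\delta\ge-O(\kappa)$, we find that
\[
H(S)\le h+3t\delta+O\big(t(\kappa+l)\big).
\]
By Lemma \ref{lem:wide}, the left side is at least $h+\beta_n-O(1)$. This is (\ref{eq:I}).
\end{proof}

\subsection{Deleting a row and a column}

\begin{prop}\label{prop:delete}
Inequality (\ref{eq:II}) holds.
\end{prop}

\begin{proof}
Write
\[
A_n=\begin{pmatrix}A'&b\\c&x\end{pmatrix},\qquad A'=A_{n-1}.
\]
Let $U'$ be $U$ without its last column, and $V'$ be $V$ without its last row. Then
\[
T'=\begin{pmatrix}U'\\c\end{pmatrix}(A')^{-1}\begin{pmatrix}V'&b\end{pmatrix}\bmod\Z
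\]
is a copy of $T_{n-1}(k+1,l+1)$. Consider also the rational matrix, not reduced modulo $\Z$,
\[
G=\begin{pmatrix}G_{11}&G_{12}\\G_{21}&G_{22}\end{pmatrix}=\begin{pmatrix}U\\e^{\top}\end{pmatrix}A_n^{-1}\begin{pmatrix}V&e\end{pmatrix}.
\]
When $A_n$ and $A'$ are nonsingular, the formula for the inverse of a block matrix gives
\[
T'\equiv\begin{pmatrix}G_{11}-G_{12}G_{21}/G_{22}&-G_{12}/G_{22}\\-G_{21}/G_{22}&-1/G_{22}\end{pmatrix}\pmod\Z .
\]
So $H(T')\lesssim H(G)$.

On the good event, the entries of $G$ are at most $N^{O(1)}$ in absolute value. Their integer parts therefore have entropy $O(klL)$. Modulo $\Z$, the blocks $G_{11},G_{12},G_{21}$ are $T$, $[e]$ and $[e^\top]$. These three determine $G_{22}$ modulo $\Z$, since $T$ determines the pairing. Hence
\begin{align*}
H(T')&\lesssim H(T)+H([e]\mid T)+H([e^\top]\mid T)\\
&=H(T)+2\ell_n-\eps_n(k,l)-\eps_n(l,k).
\end{align*}
By Lemma \ref{lem:basic}, we may exchange $(k+l+2)\ell_n$ for $(k+l+2)\ell_{n-1}$. The inequality becomes
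\[
\eps_n(k,l)+\eps_n(l,k)\lesssim\Phi_{n-1}(k+1,l+1)-\Phi_n(k,l),
\]
which is (\ref{eq:II}).
\end{proof}

\section{From columns to the cokernel}\label{sec:group}

\textit{Short Summary.} The quantity $\beta_n$ measures how evenly a column is spread in a given group. It says nothing directly about the group. We show that if $\beta$ is small at the preceding sizes, then $\Lambda_n$ is nearly cyclic and its order has large entropy.

\medskip
Fix $k$ and $l$, and omit them from the notation where possible. Put $\Sigma_n=\sum_{s=1}^{r+1}\beta^+_{n-s}$.

\begin{prop}\label{prop:group}
We have:
\begin{itemize}
\item[(A)] $\ell_n-H(D_n)\lesssim CL\,\Sigma_n$;
\item[(B)] $\Phi_n(k,l)\lesssim k\beta_n(k,l)+l\beta_n(l,k)+CL^2\,\Sigma_n$.
\end{itemize}
\end{prop}

For a nonsingular integer matrix $A$, let $d_1(A),d_2(A),\dots$ be its invariant factors, ordered so that $d_{i+1}\mid d_i$ and extended by $1$'s. Put $\Delta_j(A)=\prod_{i>j}d_i(A)$.

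Let $b$ and $c$ be the column and row that border $A_m$ in $A_{m+1}$, without the corner entry. Define
\[
\theta_m=cA_m^{-1}b\bmod\Z,\qquad\iota_m=d_1(A_m)/\ord(\theta_m).
\]
The order of $\theta_m$ divides $d_1(A_m)$, so $\iota_m$ is an integer. By Schur's formula,
\begin{equation}\label{eq:schur}
\det A_{m+1}/\det A_m\equiv-\theta_m\pmod\Z .
\end{equation}
For a singular matrix, take all the $d_i$, $\Delta_j$ and $\iota_m$ to be $1$, and $\theta_m$ to be $0$.

\subsection{The pairing of a new row and a new column}

\begin{lemma}\label{lem:pairing}
For $N/3\le m<N$, with $T=T_m(k,l)$,
\[
\E\log\iota_m\lesssim L\beta_m^+,\qquad H(\theta_m\mid T)\gtrsim\E\log d_1(A_m)-(L+1)\beta_m^+ .
\]
\end{lemma}

\begin{proof}
Off the good event, replace all the groups by the trivial group. Then $T$, $[b]$ and $[c]$ determine $T_m(k+1,l+1)$, outside a negligible event. So
\[
H([b],[c]\mid T)\ge2\ell_m-\beta_m^+-O(1).
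\]
Thus the law of $([b],[c])$ given $T$ has average relative entropy at most $\beta_m^++O(1)$ with respect to the uniform law on $\Gamma\times\Gamma^*$. Let $\nu$ be the law of the pairing of a uniform pair. Relative entropy does not increase under a map. So the law of $\theta_m$ given $T$ has average relative entropy at most $\beta_m^++O(1)$ with respect to $\nu$.

We now bound $\nu$. Write $d=d_1(A_m)$. A uniform element of $\Gamma$ has order $j$ with probability at most $j/d$. Given that it does, its pairing with a uniform element of $\Gamma^*$ is uniform on $j^{-1}\Z/\Z$. So if $\theta$ has order $d/\iota$, then
\begin{equation}\label{eq:nu}
\nu(\theta)\le\#\{j:\ (d/\iota)\mid j\mid d\}/d=\tau(\iota)/d\le\iota/d,
\end{equation}
where $\tau$ is the divisor function.

There are at most $d/\iota$ elements of order $d/\iota$, and $d$ has at most $N^2$ prime factors. Hence
\[
\E_\nu\,\iota^{1/L}\le\sum_{\iota\mid d}\tau(\iota)\,\iota^{1/L-1}\le\prod_{p\mid d}\big(1-p^{1/L-1}\big)^{-2}\le e^{O(L)}.
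\]
For any law $\nu'$ and function $f$, the mean $\E_{\nu'}f$ is at most $\log\E_\nu e^f$ plus the relative entropy of $\nu'$ with respect to $\nu$. Taking $f=L^{-1}\log\iota$ proves the first claim.

For the second, $H(\theta_m\mid T)\ge-\E\log\nu(\theta_m)-\beta_m^+-O(1)$. Now apply (\ref{eq:nu}) and the first claim.
\end{proof}

\subsection{The cokernel is nearly cyclic}

\begin{lemma}\label{lem:fitting}
If $A_m$ and $A_{m+1}$ are nonsingular and $j\ge1$, then $\Delta_j(A_{m+1})$ divides $\iota_m^2\,\Delta_{j+1}(A_m)$.
\end{lemma}

\begin{proof}
Fix a prime $p$, with valuation $v_p$. Let $\lambda_i$ and $\lambda_i'$ be the valuations of $d_i(A_m)$ and $d_i(A_{m+1})$. Invariant factors interlace when a row and a column are added \cite{Thompson}:
\[
\lambda'_{i+1}\le\lambda_i,\qquad\lambda_{i+1}\le\lambda_i' .
\]
If $p\nmid\ord(\theta_m)$, then $v_p(\iota_m)=\lambda_1$, and
\[
\sum_{i>j}\lambda_i'\le\sum_{i\ge j}\lambda_i\le2v_p(\iota_m)+\sum_{i>j+1}\lambda_i .
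\]
If $p\mid\ord(\theta_m)$, then (\ref{eq:schur}) shows that
\[
\sum_i\lambda_i'=\sum_i\lambda_i-v_p(\ord\theta_m)=v_p(\iota_m)+\sum_{i\ge2}\lambda_i .
\]
Subtracting the inequalities $\lambda_i'\ge\lambda_{i+1}$ for $i\le j$ gives $\sum_{i>j}\lambda_i'\le v_p(\iota_m)+\sum_{i>j+1}\lambda_i$.
\end{proof}

Outside a negligible event, $\Delta_{r+1}(A_{m-r})=1$, by Lemma \ref{lem:good}. Applying Lemma \ref{lem:fitting} $r$ times, and then Lemma \ref{lem:pairing}, we obtain
\begin{equation}\label{eq:cyclic}
\E\log\Delta_1(A_m)\lesssim2\sum_{s=1}^r\E\log\iota_{m-s}\lesssim2L\,\Sigma_n\qquad\text{for }m\in\{n-1,n\}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:group}}

\paragraph{Part (A).}
Let $T=T_{n-1}(k,l)$. On the good event, $T$ determines $D_{n-1}$. By (\ref{eq:schur}), $\theta_{n-1}$ is then determined by $T$, $D_n$ and a sign. So Lemma \ref{lem:pairing} gives
\[
H(D_n)\gtrsim H(\theta_{n-1}\mid T)\gtrsim\ell_{n-1}-\E\log\Delta_1(A_{n-1})-(L+1)\beta_{n-1}^+ .
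\]
Now use (\ref{eq:cyclic}) and $|\ell_n-\ell_{n-1}|=O(L)$.

\paragraph{Part (B).}
Let $T=T_n(k,l)$. The group $\Gamma$ depends only on $A_n$ and $U$. Given these, the columns of $T$ and the column $[v]$ are i.i.d. By the chain rule and exchangeability,
\[
H(T\mid\Gamma)\ge k\,H([v]\mid T,\Gamma)\gtrsim k\big(\ell_n-\beta_n(k,l)\big).
\]
In the same way, $H(T\mid\Gamma^*)\gtrsim l\big(\ell_n-\beta_n(l,k)\big)$.

On the good event, $\Gamma$ and $\Gamma^*$ are functions of $T$. Therefore, up to $O(1)$,
\[
H(T)=H(T\mid\Gamma)+H(T\mid\Gamma^*)+I(\Gamma;\Gamma^*)-H(T\mid\Gamma,\Gamma^*).
\]
Both groups have order $D_n$ on that event, so $I(\Gamma;\Gamma^*)\gtrsim H(D_n)$.

The kernel of $T$ in $\Z^k$ is the annihilator of $\Gamma^*$, and $T$ induces an isomorphism from the quotient onto $\Gamma$. So, given both groups, $T$ has at most $|\Aut\Lambda_n|$ possible values. Counting endomorphisms, and using that $\Lambda_n$ has at most $r$ generators,
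\[
|\Aut\Lambda_n|\le\prod_id_i(A_n)^{2i-1}\le D_n\,\Delta_1(A_n)^{2r}.
\]
Combining these bounds gives
\[
\Phi_n(k,l)\lesssim k\beta_n(k,l)+l\beta_n(l,k)+\big(\ell_n-H(D_n)\big)+2r\,\E\log\Delta_1(A_n).
\]
Part (A) and (\ref{eq:cyclic}) complete the proof. \qed

\section{Square factors of intermediate size}\label{sec:medium}

\textit{Short Summary.} We bound the probability that $p^2$ divides the determinant, uniformly for $p$ up to a stretched exponential. The proof is a first moment calculation for kernel vectors.

\begin{prop}\label{prop:medium}
For all large $n$ and all primes $p\le\exp(n^{1/3})$,
\[
\Prob(p^2\mid\det A_n)\le8/p^2+e^{-cn}.
\]
\end{prop}

Let $q$ be $p$ or $p^2$. Write $\|\cdot\|$ for the distance to the nearest integer. For $z\in(\Z/q)^n$, put
\[
|z|^2=\sum_i\|z_i/q\|^2,\qquad J_z(s)=\{j\in\Z/q:\ |jz|^2\le s\}.
\]
Since $\xi$ takes two consecutive values, there is $c_0>0$ with $|\E e^{2\pi i\theta\xi}|\le\exp(-c_0\|\theta\|^2)$ for all real $\theta$. Let $c_1>0$ be a small constant, and set
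\[
s_0=\frac{2\log(qn)}{c_0},\qquad s_1=\frac{c_1n}{\log(qn)},\qquad h=\big\lfloor\sqrt{s_1/s_0}\big\rfloor\ge n^{1/7}.
\]
By Fourier inversion applied to each row,
\begin{equation}\label{eq:rows}
\Prob(A_nz=0)\le\Big(\frac{|J_z(s_0)|+n^{-2}}q\Big)^n .
\end{equation}
Call $z$ \emph{spread} if more than $20s_1$ of its coordinates are nonzero modulo $p$.

\begin{lemma}\label{lem:count}
For $m\ge2$, at most $(Cq/(hm))^n$ spread vectors $z$ have $|J_z(s_0)|=m$.
\end{lemma}

\begin{proof}
Let $z$ be such a vector, and write $J'=J_z(s_1)$. By the triangle inequality, $J'$ contains the $h$-fold sumset of $J_z(s_0)$.

The mean of $\|j/p\|^2$ over $j\in\Z/p$ is at least $1/20$. As $z$ is spread, the mean of $|jz|^2$ over the subgroup of order $p$ in $\Z/q$ exceeds $s_1$. So $J'$ contains no nontrivial subgroup. The sumset contains $0$, and hence has trivial stabilizer. Kneser's theorem now gives
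\[
|J'|\ge h(m-1)+1\ge hm/2 .
\]

For $y\in\Z/q$, let $\phi(y)$ be the mean of $\|jy/q\|^2$ over $j\in J'$. Then $\sum_i\phi(z_i)\le s_1$. So $\phi(z_i)\le1/100$ for all but at most $100s_1$ indices $i$.

If $\phi(y)\le1/50$, then the mean of $\cos(2\pi jy/q)$ over $J'$ is at least $1/2$. By Parseval's identity, there are at most $4q/|J'|\le8q/(hm)$ such $y$.

By Hoeffding's inequality and a union bound over $y$, there is a list of $O(\log q)$ elements of $J'$ whose empirical mean $\tilde\phi$ is within $1/400$ of $\phi$ everywhere. The set $\{y:\tilde\phi(y)\le3/200\}$ depends only on this list. It has at most $8q/(hm)$ elements, and it contains all but at most $100s_1$ coordinates of $z$.

We specify $z$ by giving the list, the exceptional indices, the exceptional coordinates, and then the other coordinates. The number of choices is at most
\[
q^{O(\log q)}\cdot2^n\cdot q^{100s_1}\cdot\big(8q/(hm)\big)^n .
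\]
The first three factors are $e^{O(n)}$, because $\log q\le2n^{1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:medium}]
By (\ref{eq:rows}) and Lemma \ref{lem:count}, the expected number of spread vectors in the kernel of $A_n$ modulo $q$ is at most
\[
(1+n^{-2})^n+\sum_{m=2}^q\Big(\frac{C(m+1)}{hm}\Big)^n\le2 .
\]

A fixed nonzero vector lies in the kernel modulo $p$ with probability at most $(1-\alpha)^n$. At most $(n+1)e^{20c_1n}$ vectors modulo $p$ have at most $20s_1$ nonzero coordinates. If $c_1$ is small, then outside an event of probability $e^{-cn}$ none of them, apart from zero, is in the kernel. In that case every kernel vector of order $q$ modulo $q$ is spread, for both values of $q$.

Suppose that $p^2\mid\det A_n$. In the Smith form of $A_n$, either two diagonal entries are divisible by $p$, or one is divisible by $p^2$. In the first case there are at least $p^2-1$ nonzero kernel vectors modulo $p$. In the second there are at least $p^2-p$ kernel vectors of order $p^2$ modulo $p^2$. By Markov's inequality,
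\[
\Prob(p^2\mid\det A_n)\le\frac2{p^2-1}+\frac2{p^2-p}+e^{-cn}\le\frac8{p^2}+e^{-cn}.\qedhere
\]
\end{proof}

\begin{thebibliography}{GGMT}
\bibitem[ACGM]{ACGM} P. Ayre, A. Coja-Oghlan, P. Gao and N. M\"uller, The satisfiability threshold for random linear equations, \emph{Combinatorica} 40 (2020).
\bibitem[ASS]{ASS} M. Aizenman, R. Sims and S. Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, \emph{Phys. Rev. B} 68 (2003).
\bibitem[Buk]{Bukh} B. Bukh, Sums of dilates, \emph{Combin. Probab. Comput.} 17 (2008).
\bibitem[Ebe]{Eberhard} S. Eberhard, The characteristic polynomial of a random matrix, \emph{Combinatorica} 42 (2022).
\bibitem[GGMT]{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.
\bibitem[KKS]{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi, On the probability that a random $\pm1$-matrix is singular, \emph{J. Amer. Math. Soc.} 8 (1995).
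\bibitem[LTV]{LTV} G. Livshyts, K. Tikhomirov and R. Vershynin, The smallest singular value of inhomogeneous square random matrices, \emph{Ann. Probab.} 49 (2021).
\bibitem[Lvo]{Lvov} N. Lvov, Universality results for random matrices over finite local rings, arXiv:2601.10821.
\bibitem[Map]{Maples} K. Maples, Singularity of random matrices over finite fields, arXiv:1012.2372.
\bibitem[Mon]{Montanari} A. Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008).
\bibitem[NV11]{NV11} H. Nguyen and V. Vu, Optimal inverse Littlewood--Offord theorems, \emph{Adv. Math.} 226 (2011).
\bibitem[NV14]{NV14} H. Nguyen and V. Vu, Random matrices: law of the determinant, \emph{Ann. Probab.} 42 (2014).
\bibitem[NW]{NW} H. Nguyen and M. M. Wood, Random integral matrices: universality of surjectivity and the cokernel, \emph{Invent. Math.} 228 (2022).
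\bibitem[Sha]{Shah} R. Shah, Determinants of binary matrices achieve every integral value in $\Omega(2^n/n)$, \emph{Linear Algebra Appl.} 645 (2022).
\bibitem[She]{Shen} J. Shen, Quantitative universality for cokernels of matrices with symmetries, arXiv:2601.09704.
\bibitem[Tao]{Tao} T. Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} 19 (2010).
\bibitem[Tho]{Thompson} R. C. Thompson, Interlacing inequalities for invariant factors, \emph{Linear Algebra Appl.} 24 (1979).
\bibitem[Tik]{Tik} K. Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.} 191 (2020).
\bibitem[Vu14]{Vu14} V. Vu, Combinatorial problems in random matrix theory, \emph{Proceedings of the International Congress of Mathematicians}, Seoul, 2014.
\bibitem[Vu21]{Vu21} V. Vu, Recent progress in combinatorial random matrix theory, \emph{Probab. Surv.} 18 (2021).
\bibitem[Woo]{Wood} M. M. Wood, Random integral matrices and the Cohen--Lenstra heuristics, \emph{Amer. J. Math.} 141 (2019).
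\end{thebibliography}

\end{document}
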